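\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{eps}[definition]{Examples}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}

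\begin{document}

\begin{center}
{\Large\bf Finite orbits for nilpotent groups of analytic diffeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every nilpotent group of real analytic diffeomorphisms of a compact manifold with non-zero Euler characteristic has a finite orbit, in any dimension. The main step is a localization formula: the Lefschetz number of an analytic map is a weighted Euler characteristic of its fixed set, with integer weights preserved by all local symmetries of the map. The weights are built from jets of transformations resembling the holonomy transformations of a singular foliation.

The same formula holds for vector fields. We deduce that a connected Lie group has a fixed point in every analytic action on a compact manifold with non-zero Euler characteristic if and only if it is supersoluble.
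\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{History and motivation}

Let $M$ be a closed manifold with $\chi(M)\neq0$. By a theorem of Fuller \cite{Fu}, every diffeomorphism of $M$ has a periodic point. We are interested in what remains of this when one diffeomorphism is replaced by a group. The question has two classical forms.

\begin{itemize}
\item \emph{Does every abelian, or nilpotent, group of diffeomorphisms of $M$ have a finite orbit?} For surfaces this has a long history, which includes work of Bonatti \cite{Bo89,Bo90} on commuting maps close to the identity, of Ghys \cite{Gh} on nilpotent groups of analytic diffeomorphisms of the sphere, and of Franks--Handel--Parwani \cite{FHP} on abelian groups. It ends with a positive answer for locally nilpotent groups of $C^1$ diffeomorphisms, see Rib\'on \cite{Ri}. These arguments are two-dimensional. Bonatti and Santiago \cite[\S1]{BS} describe the fixed point problem for two commuting diffeomorphisms as wide open in higher dimensions.

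\item \emph{Which connected Lie groups must have a fixed point in $M$?} On surfaces, abelian and nilpotent groups do, by Lima \cite{Li} and Plante \cite{Pl}. The affine group of the line acts smoothly on $S^2$ without fixed points \cite{Li}. Hirsch and Weinstein \cite{HW} proved, however, that every \emph{analytic} action of a supersoluble group on such a surface has a fixed point; see also \cite{HT}. Beyond surfaces, there are Bonatti's theorem on analytic actions of $\R^2$ in dimension at most $4$ \cite{Bo92} and a local version for abelian Lie algebras in dimension $3$ \cite{Hi}.
\end{itemize}

We answer both questions for analytic actions in every dimension.

The natural strategy for the first one, used in low dimensions by Ghys \cite{Gh} and Farb--Shalen \cite{FS}, is to take a central element $f$ with Lefschetz number $L(f)\ne0$ and restrict the action to the analytic set $\Fix(f)$. The difficulty is that the hypothesis is lost: $\Fix(f)$ may have Euler characteristic zero. To continue by induction we need a subset of $\Fix(f)$ which has non-zero Euler characteristic and is still invariant under the group.

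\subsection*{Tools and summary of results}

Our construction of this subset has a parallel in the treatment of holonomy for singular foliations by Androulidakis and Zambon \cite{AZ}. Their holonomy transformations are germs of foliation-preserving maps between slices, taken modulo flows of $I_x\cF$. This ambiguity vanishes to one order more than the foliation, so it does not affect the linear action on the normal space. The isotropy group then gives a local model $(H_x\times N_xL)/H_x^x$, which is best behaved when that group is compact.

We work at the zeros of a vector field $X$. We consider the germs which preserve the foliation generated by $X$ up to terms quadratic in $X$. The displacement of a map $f$ is a vector field up to just such terms, so maps are covered too. We differ from \cite{AZ} in allowing arrows between different leaves and in keeping jets of high order. The isotropy groups are then non-compact Lie groups. The index is a homotopy invariant, and this lets us replace them by their maximal compact subgroups.

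Our results are the following.

\begin{itemize}
\item The index of an analytic vector field at a compact isolated set of zeros is $\int\mu\,d\chi$, for an integer-valued constructible function $\mu$ invariant under all the germs above (Thm.~\ref{thm:loc}). In particular $L(f)=\int_{\Fix(f)}\mu\,d\chi$, with $\mu$ invariant under the centralizer of $f$ (Cor.~\ref{cor:lef}). No non-degeneracy is assumed.

\item \emph{Every analytic action of a nilpotent group on a compact manifold with $\chi\neq0$ has a finite orbit} (Thm.~\ref{thm:nil}). The group need not be finitely generated, and its elements need not be isotopic to the identity.

\item \emph{A connected Lie group has a fixed point in every analytic action on a compact manifold with $\chi\neq0$ if and only if it is supersoluble} (Thm.~\ref{thm:lie}).

\item We obtain compact orbits for semisimple groups, compact leaves for foliated bundles, and a bound on the derived length of nilpotent groups of diffeomorphisms (\S\ref{sec:appl}).
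\end{itemize}

Analyticity is used throughout, and we make no claim about smooth diffeomorphisms.

Several further ingredients have precedents. Partitioning a manifold by the isomorphism type of a jet is a device of Gromov \cite{Gr}. Maximal compact symmetry groups of germs describe neighbourhoods of singular strata in the work of Rim\'anyi--Sz\H ucs \cite{RS}. Radial extension of vector fields is due to M.-H.~Schwartz \cite{Sc}. Formulas of the same shape as ours were proved under special hypotheses by Goresky--MacPherson \cite{GM}, for weakly hyperbolic maps, and by Behrend \cite{Be}, for symmetric obstruction theories.

\medskip
\noindent\textbf{Notation:} Analytic means real analytic. We put $K=O(n)$, where $n=\dim M$, and give all representations of $K$ invariant inner products. The symbol $\dist$ denotes the minimum of $1$ and the Euclidean distance, with $\dist(\cdot,\emptyset)=1$. For a map $\xi$ defined near $v\in\R^n$, we write $j^k_v\xi$ for the Taylor polynomial of degree $k$ of $w\mapsto\xi(v+w)$ at $0$.

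\section{Background material}

We collect here the known results that will be used.

\subsection{Indices}

Let $U\subset M$ be compact, and let $V$ be a continuous vector field which is defined and non-zero near the frontier of $U$. Then $\Ind(V,U)$ is the Poincar\'e--Hopf index of any continuous extension to $U$. A \emph{block} of a vector field $X$ is a compact, relatively open subset $Z_0$ of its zero set. Its index $\Ind(X,Z_0)$ is the index in a small neighbourhood.

The Euler characteristic with compact supports $\chi_c$ is additive on relatively compact subanalytic sets. On a $d$-dimensional manifold of this kind it equals $(-1)^d\chi$. We write $\int\mu\,d\chi=\sum_j j\,\chi_c(\mu^{-1}(j))$.

\subsection{Tame geometry}

We call a set or a map \emph{definable} if it is globally subanalytic \cite{DM}. Semialgebraic sets and maps are definable, and so are analytic maps restricted to compact semianalytic sets.

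\begin{enumerate}
\item[(T1)] \emph{\L ojasiewicz inequality} \cite{BM88,DM}. Let $a,b\colon A\to[0,1]$ be continuous definable functions on a closed set $A\subset\R^N$, with $a^{-1}(0)\subset b^{-1}(0)$. Then $b^m\le C\,a$ for an integer $m\ge1$ and a continuous function $C>0$ on $A$. (To reduce to the compact case, divide $a$ and $b$ by $1+|p|$ and add a point at infinity.)

\item[(T2)] \emph{Curve selection} \cite{BM88,DM}. A point in the closure of a definable set $A$ is the initial point of an analytic arc which lies in $A$ for $t>0$.

\item[(T3)] \emph{Hardt triviality} \cite[Thm.~9.3.2]{BCR}. A continuous semialgebraic map is topologically trivial over each piece of some finite semialgebraic partition of its image, compatibly with finitely many given semialgebraic subsets of the source. The pieces can be taken contractible. Also, by definable choice \cite{DM}, the classes of a semialgebraic equivalence relation are the fibres of a semialgebraic map, possibly discontinuous.

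\item[(T4)] \emph{Analytic sets.} The ring of germs of analytic functions along a compact semianalytic set is Noetherian \cite{Fr}. Hence a decreasing sequence of compact zero sets of analytic functions on $M$ is stationary. The zero set of a coherent ideal on a closed analytic manifold is the zero set of a global analytic function \cite{Ca}; we call it an \emph{analytic subset}.
\end{enumerate}

\subsection{Compact transformation groups}

\begin{enumerate}
\item[(K1)] \emph{Mostow's theorem} \cite{Mo}. Let $G$ be a Lie group and $G'$ a closed subgroup, both with finitely many components. Let $K$ be a maximal compact subgroup of $G$. Then $G/G'$ is a $K$-equivariant vector bundle over one $K$-orbit.

\item[(K2)] \emph{Palais's covering homotopy theorem} \cite[Thm.~II.7.3]{Br}. Let $A$ be a metrizable $K$-space. A homotopy of the identity of $A/K$ which preserves orbit types lifts to an equivariant homotopy of the identity of $A$.
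\end{enumerate}

The next lemma is standard obstruction theory. The weights in our formula will be degrees of the extensions it provides.

\begin{lemma}\label{lem:ext}
Let $H\subset O(n)$ be a closed subgroup and $\R^n=N\oplus T$ an invariant orthogonal splitting. Every equivariant map from the unit sphere $S(N)$ to $\R^n\setminus0$ extends to an equivariant map $S^{n-1}\to\R^n\setminus0$.
\end{lemma}

\begin{proof}
Write $S^{n-1}=(S(N)\times D(T))\cup(D(N)\times S(T))$, where $D$ denotes the unit disc. Extend over the first part by projecting to $S(N)$. The second part is obtained from its boundary by attaching finitely many cells $H/H'\times D^j$ \cite{Il}. The interior of $D^j$ embeds in the $H'$-fixed part of $S^{n-1}$, so $j\le d-1$, where $d=\dim(\R^n)^{H'}$. Extending over the cell means extending a map $S^{j-1}\to(\R^n)^{H'}\setminus0$ over $D^j$. The target is $(d-2)$-connected, so this is possible.
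\end{proof}

\section{Symmetries and their jets}\label{sec:sym}

In \S\ref{sub:sym} we define symmetries and state the localization theorem. In \S\ref{sub:frames} we replace symmetries by their jets, and in \S\ref{sub:natural} we study the subsets of $M$ cut out by these jets.

Until the end of \S\ref{sec:loc}, $X$ is an analytic vector field on an analytic manifold $M$ of dimension $n\ge1$, and $Z_0$ is a block of $X$. Shrinking $M$, we assume that $Z_0$ is the whole zero set.

\subsection{Symmetries}\label{sub:sym}

Let $I$ be the ideal sheaf generated by the components of $X$.

\begin{definition}
Let $x,y\in Z_0$. A \emph{symmetry from $x$ to $y$} is a germ of analytic diffeomorphism $\gamma\colon(M,x)\to(M,y)$ such that the components of $\gamma^*X-\lambda X$ lie in $I^2$, for some positive analytic germ $\lambda$.
\end{definition}

\begin{eps}\label{ex:sym}
(i) A diffeomorphism which preserves $Z_0$ and multiplies $X$ by a positive constant gives symmetries.

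(ii) Let $f$ be an analytic self-map of a closed manifold with an analytic metric. Put $X(x)=-\exp_x^{-1}f(x)$ near $Z_0=\Fix(f)$. By the Lefschetz--Hopf theorem, $\Ind(X,Z_0)=L(f)$. In any chart $I$ is generated by the components of $\mathrm{id}-f$, and $X\equiv\mathrm{id}-f$ modulo $I^2$. So the class of $X$ modulo $I^2$ does not depend on the metric. If an analytic diffeomorphism $\gamma$ commutes with $f$, then $\gamma^*X$ is the field defined by $f$ and the pulled back metric. Hence the germs of $\gamma$ along $\Fix(f)$ are symmetries.
\end{eps}

The following theorem is proved in \S\ref{sec:loc}.

\begin{thm}\label{thm:loc}
There are zero sets of analytic functions $Z_0\supset Z_1\supset\dots\supset Z_r=\emptyset$ and a function $\mu\colon Z_0\to\Z$ such that:
\begin{enumerate}
\item[a)] each $Z_i\setminus Z_{i+1}$ is an analytic submanifold on which $\mu$ is locally constant;
\item[b)] if there is a symmetry from $x$ to $y$, then $x$ and $y$ lie in the same $Z_i\setminus Z_{i+1}$, and $\mu(x)=\mu(y)$;
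\item[c)] $\Ind(X,Z_0)=\int_{Z_0}\mu\,d\chi$.
\end{enumerate}
\end{thm}

Applied to Example \ref{ex:sym}(ii), it gives:

\begin{cor}\label{cor:lef}
Let $f$ be an analytic self-map of a closed analytic manifold, and let $\Gamma$ be a group of analytic diffeomorphisms commuting with $f$. Then $L(f)$ is an integer combination of numbers $\chi_c(S)$, where each $S$ is a $\Gamma$-invariant union of components of $Z\setminus Z'$, for some $\Gamma$-invariant analytic subsets $Z'\subset Z\subset\Fix(f)$.
\end{cor}

\begin{remark}
The filtration is needed even when $Z_0$ is smooth. The field $X=z(y\partial_z-z\partial_y)$ on $S^2$ vanishes exactly on the equator, which has index $2$ and Euler characteristic $0$. Symmetries cannot move the two points $(\pm1,0,0)$ to the rest of the equator, since $X$ vanishes there to second order.
\end{remark}

\subsection{Frames}\label{sub:frames}

Embed $M$ properly and analytically in a Euclidean space, and give it the induced metric. Fix a compact semianalytic neighbourhood $M_0$ of $Z_0$.

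A \emph{frame} at $x\in M_0$ is a triple $p=(\varphi,\lambda,Q)$ of analytic germs at $0\in\R^n$. Here $\varphi\colon(\R^n,0)\to(M,x)$ is a diffeomorphism, $\lambda$ is a positive function, and $Q$ takes values in the bilinear maps $\R^n\times\R^n\to\R^n$. We write $x(p)=x$ and
\[
X^p=\lambda\,\xi+Q(\xi,\xi),\qquad\text{where }\xi=\varphi^*X .
\]
We require $\|Q(0)\|\,|\xi(0)|\le\lambda(0)/2$, so that $X^p(0)=0$ exactly when $x\in Z_0$. If $x\in Z_0$, the requirement holds automatically for $p$ and for all nearby triples. Precomposing the three germs with the translation by a small vector $v$ gives a frame $p_v$ at $\varphi(v)$.

Let $J^k$ be the space of polynomial maps $\R^n\to\R^n$ of degree at most $k$, where $k\geq 1$. The group $K$ acts on it by conjugation. Let $J^k_0$ be the subspace of maps vanishing at $0$. Put
\[
\theta^k(p)=j^k_0X^p\in J^k,\qquad\text{so that}\qquad\theta^k(p_v)=j^k_vX^p .
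\]
This depends only on the jets of $\varphi,\lambda,Q$ of orders $k+1,k,k$. Let $\cP^k$ be the space of such jets of frames, and $\cP^k_A$ its part over $A\subset M_0$.

We identify an element of $\cP^k$ with the unique frame for which $\exp_x^{-1}\circ\,\varphi$, $\lambda$ and $Q$ are polynomials of degrees at most $k+1,k,k$. As coordinates we use $x$, the coefficients, $1/\lambda(0)$ and $1/\det(d\varphi(0)^*d\varphi(0))$. Then $\cP^k$ is a closed definable set, and $\theta^k$ is continuous and definable. Functions and conditions on jets of one order are pulled back to higher orders by truncation, and we omit the order when it is clear.

The orthonormal frame bundle $O$ of $M_0$ is a compact subset of $\cP^k$: an isometry $u\colon\R^n\to T_xM$ corresponds to $(\exp_x\circ\,u,1,0)$. On $O$ the map $\theta^k$ is $K$-equivariant.

Changes of frame at a zero are described by a subgroup of Mather's contact group. Consider pairs of germs $g=(\varphi,a)$, where $\varphi$ is a diffeomorphism of $(\R^n,0)$ and $a(v,\xi)=\lambda(v)\xi+O(|\xi|^2)$ with $\lambda>0$. They act on germs of vector fields vanishing at $0$ by
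\[
(g\cdot\beta)(v)=a\bigl(v,\varphi^*\beta(v)\bigr),
\]
and they form a group under composition. Their $k$-jets form a semialgebraic Lie group $G^k$, a semidirect product of $GL_n(\R)\times\R_{>0}$ with a unipotent group. It contains $K$ as a maximal compact subgroup. It acts semialgebraically on $J_0^k$ by polynomial maps of degree at most $k$, extending the action of $K$.

\begin{lemma}\label{lem:frames}
Let $x_0\in Z_0$, and let $j(x)$ be the $k$-jet of $X$ at $x$ in a fixed chart around $x_0$.
\begin{enumerate}
\item[a)] Near any frame at $x_0$ there is an analytic map $p\mapsto g(p)\in G^k$ such that $\theta(p)=g(p)\cdot j(x(p))$ whenever $x(p)\in Z_0$.
\item[b)] The set $\theta(\cP^k_{x_0})$ is a $G^k$-orbit. Each of its points has a neighbourhood in the orbit which is covered by a compact subset of $\cP^k_{x_0}$.
\item[c)] Points related by a symmetry give the same orbit.
\end{enumerate}
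\end{lemma}

\begin{proof}
For a), work in the chart and take the jet of $(\varphi-x(p),a)$ with $a(v,\xi)=\lambda(v)\xi+Q(v)(\xi,\xi)$.

Conversely, represent $g\in G^k$ by polynomials $(\varphi,a)$, and write $a=\lambda(v)\xi+q(v,\xi)(\xi,\xi)$ with $q$ depending linearly on $a$. Setting $Q(v)=q(v,\varphi^*X(v))$ defines a continuous map $G^k\to\cP^k_{x_0}$ whose composition with $\theta$ is $g\mapsto g\cdot j(x_0)$. Semialgebraic orbits are locally closed, so this last map is open onto the orbit. This proves b).

For c), let $\gamma$ be a symmetry from $x_0$ to $y$ and $\varphi$ a chart at $x_0$. Then $(\gamma\circ\varphi)^*X=X^p$ for a frame $p=(\varphi,\lambda,Q)$ at $x_0$, so the two orbits meet.
\end{proof}

\subsection{Natural sets}\label{sub:natural}

\begin{definition}
A subset $Z\subset Z_0$ is \emph{natural} if $\cP^k_Z=\theta^{-1}(\Sigma)$ for some $k$ and some $G^k$-invariant real algebraic set $\Sigma\subset J^k_0$.
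\end{definition}

By Lemma \ref{lem:frames}, every such $\Sigma$ defines a natural set, and natural sets are invariant under symmetries. The set $Z_0$ is natural.

Since $G^k$ acts by maps of bounded degree, the ideal of $\Sigma$ is generated by a finite-dimensional invariant space of polynomials. Evaluating them gives an equivariant polynomial map $h$ from $J^k_0$ to a finite-dimensional $G^k$-module, with $h^{-1}(0)=\Sigma$. We call $h$ an \emph{equation} of $\Sigma$, and we extend it to a $K$-equivariant map on $J^k$ with the same zero set:
\[
\hat h(\beta)=\bigl(\beta(0),\,h(\beta-\beta(0))\bigr).
\]
For an orthonormal frame $u$ at $x$, the number $|\hat h(\theta(u))|^2$ depends only on $x$. It defines an analytic function on $M$ with zero set $Z$. By (T4), \emph{decreasing sequences of natural sets are stationary.}

The \emph{total derivative} of a polynomial map $P$ on $J^l$ is the polynomial map on $J^{l+1}$ given by
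\[
DP(\beta)\,w=\frac{d}{dt}\Big|_{t=0}P(j^l_{tw}\beta),\qquad w\in\R^n .
\]
The next lemma says that finite jets detect a smooth open part of any natural set. It is proved in Appendix \ref{app:smooth}.

\begin{lemma}\label{lem:smooth}
Let $Z\neq\emptyset$ be natural. There are integers $l,c$ and an equation $h$ of the Zariski closure of $\theta^l(\cP_Z)$ such that:
\begin{enumerate}
\item[a)] $\hat h\circ\theta^l$ vanishes exactly on $\cP_Z$, and the maximal rank of $D\hat h$ on $\theta(\cP_Z)$ is $c$;
\item[b)] if $p\in\cP_Z$ and $D\hat h(\theta(p))$ has rank $c$, then near $x(p)$ the set $Z$ is an analytic submanifold of codimension $c$, whose tangent space in the frame $p$ is $\ker D\hat h(\theta(p))$;
\item[c)] on $\{\hat h=0\}$ the rank of $D\hat h$ is constant along $G^{l+1}$-orbits.
\end{enumerate}
\end{lemma}

\section{Localization of the index}\label{sec:loc}

We prove Theorem \ref{thm:loc} by removing one stratum of zeros at a time. The modified vector fields are neither analytic nor invariant under symmetries. What they retain is that they are computed from a finite jet of $X$, by a rule which makes sense in every frame. We formalize this in \S\ref{sub:fields}. The rest of the section carries out one step of the induction.

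\subsection{Natural vector fields}\label{sub:fields}

\begin{definition}\label{def:field}
Let $Z$ be a natural set. A \emph{natural field around $Z$} is a continuous $K$-equivariant map $F\colon\Omega\to\R^n\setminus0$, where $\Omega\subset J^k$ is open, semialgebraic and $K$-invariant, such that
\[
\theta^k(\cW\setminus\cP_Z)\subset\Omega\quad\text{for some open neighbourhood $\cW$ of $\cP^k_Z$ in $\cP^k$.}
\]
\end{definition}

A natural field defines a continuous vector field $V_F(x)=u\,F(\theta(u))$, $u\in O_x$. It is defined and non-zero on $U\setminus Z$, for a small compact neighbourhood $U$ of $Z$. We put $\Ind(F)=\Ind(V_F,U)$, which is $0$ if $Z=\emptyset$.

\begin{prop}\label{prop:step}
Let $F$ be a natural field around a natural set $Z\ne\emptyset$. Then there are a natural set $Z'\subsetneq Z$ and a natural field $F'$ around $Z'$ with the following properties. The set $S=Z\setminus Z'$ is an analytic submanifold. It has a finite partition into open and closed subsets $S_\alpha$, invariant under symmetries, and there are integers $\mu_\alpha$ with
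\[
\Ind(F)=\Ind(F')+\sum_\alpha\mu_\alpha\,\chi_c(S_\alpha).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
The map $F(\beta)=\beta(0)$ on $\{\beta(0)\neq0\}$ is a natural field around $Z_0$, and $V_F=X$. Apply Prop.~\ref{prop:step} repeatedly, setting $\mu=\mu_\alpha$ on $S_\alpha$. The natural sets decrease strictly, so we reach the empty set after finitely many steps.
\end{proof}

For the rest of this section we fix $Z$ and $F\colon\Omega\to\R^n\setminus0$, with $\Omega\subset J^k$. We take $l,c,h$ from Lemma \ref{lem:smooth}.

\subsection{The local model}

Put $d(p)=\dist(x(p),Z)$, and let $A$ be the set of $p\in\cP^k\setminus\cP_Z$ with $\theta(p)\notin\Omega$. By Def.~\ref{def:field}, the closure of $A$ misses $\cP_Z$. Apply (T1) to the functions $\dist(\theta(p),J^k\setminus\Omega)$ and $d(p)\dist(p,A)$. We obtain one integer $m\geq1$ such that
\begin{equation}\label{eq:loj}
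\dist\bigl(\theta^k(p),J^k\setminus\Omega\bigr)\ge\mathrm{const}\cdot d(p)^m\qquad\text{near each point of }\cP_Z,
\end{equation}
with a positive constant depending on the point.

Put $k'=\max(k+m,l+1)$, and let $\Sigma\subset J^{k'}_0$ be the Zariski closure of $\theta^{k'}(\cP_Z)$. It is $G^{k'}$-invariant, and $\theta^{-1}(\Sigma)=\cP_Z$. On $\Sigma$ the rank of $D\hat h$ is at most $c$. Let $\Sigma^c$ be the non-empty, invariant, Zariski open subset where it equals $c$. For $\sigma\in\Sigma^c$ put
\[
T_\sigma=\ker D\hat h(\sigma),\qquad N_\sigma=T_\sigma^\perp,\qquad e(\sigma,v)=j^k_v\sigma\in J^k .
\]
We write $v=v^T+v^N$ for the corresponding decomposition of $v\in\R^n$. The map $v\mapsto F(e(\sigma,v))$ is what our vector field becomes when $X$ is replaced by its Taylor polynomial $\sigma$.

\begin{lemma}\label{lem:model}
There is a finite partition of $\Sigma^c$ into $G^{k'}$-invariant semialgebraic sets $\Sigma_\alpha$ such that each $\Sigma_\alpha$ which meets $\theta(\cP_Z)$ carries the following data.
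\begin{enumerate}
\item[a)] A continuous, semialgebraic, $K$-invariant function $\varepsilon>0$ such that $e$ maps
\[
\cC_\alpha=\{(\sigma,v)\in\Sigma_\alpha\times\R^n:\ |v^T|<|v^N|,\ |v|<\varepsilon(\sigma)\}
\]
into $\Omega$.
\item[b)] A continuous $K$-equivariant family of positively homogeneous maps $R_\sigma\colon\R^n\to\R^n$, $\sigma\in\Sigma_\alpha$, which vanish only at $0$ and all have the same mapping degree $\mu_\alpha$.
\item[c)] A $K$-equivariant homotopy $\Phi_s\colon\cC_\alpha\to\R^n\setminus0$ with $\Phi_0=F\circ e$ and $\Phi_1(\sigma,v)=R_\sigma(v^N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be a semialgebraic map on $\Sigma^c$ whose fibres are the $G^{k'}$-orbits. On any invariant semialgebraic subset, the discontinuities of the restriction of $q$ form an invariant set of smaller dimension. So $\Sigma^c$ is a finite disjoint union of invariant semialgebraic sets $A$ on which $q$ is continuous. For each of them apply (T3) to two maps:
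\begin{itemize}
\item the map $A\times\R^n\to q(A)$, with the subsets $A\times\{0\}$ and
\[
\cB=\{(\sigma,v):\ v\ne0,\ |v^T|\le|v^N|,\ e(\sigma,v)\notin\Omega\};
\]
\item the map $A/K\to q(A)$, with the orbit type strata. Here $A/K$ is realized as a semialgebraic set by generators of the $K$-invariant polynomials.
\end{itemize}
Take a common refinement with contractible pieces, and let the $\Sigma_\alpha$ be their preimages. Suppose that $\Sigma_\alpha$ contains an orbit $\cO=\theta(\cP_x)$ with $x\in Z$.

a) Let $p$ range over a compact subset of $\cP^{k'}_x$, put $\sigma=\theta^{k'}(p)$, and let $v$ be small with $|v^T|\le|v^N|$. By Lemma \ref{lem:smooth} b), $d(p_v)\ge\mathrm{const}\cdot|v|$. By Taylor's formula,
\[
e(\sigma,v)-\theta^k(p_v)=O(|v|^{m+1}).
\]
So \eqref{eq:loj} gives $e(\sigma,v)\in\Omega$ for small $v\neq0$, uniformly in $p$. By Lemma \ref{lem:frames} b), the part of $\cB$ over $\cO$ does not accumulate on $\cO\times\{0\}$. By triviality, the part of $\cB$ over $\Sigma_\alpha$ does not accumulate on $\Sigma_\alpha\times\{0\}$. Let $\varepsilon(\sigma)$ be the $\dist$ from $(\sigma,0)$ to this part.

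b) Contracting $q(\Sigma_\alpha)$ to a point deforms $\Sigma_\alpha/K$ into $\cO/K$, preserving orbit types. By (K2) and then (K1), there is a $K$-equivariant homotopy $r_t\colon\Sigma_\alpha\to\Sigma_\alpha$ from the identity to a map into a single orbit $K\cdot\sigma_0$. By homotopy invariance of $K$-vector bundles, there is a continuous equivariant family $B_t(\sigma)\in O(n)$, with $B_0=\mathrm{id}$, which carries $T_\sigma$ and $N_\sigma$ to $T_{r_t\sigma}$ and $N_{r_t\sigma}$.

Define $f_\sigma\colon S(N_\sigma)\to\R^n\setminus0$ by $f_\sigma(v)=F(e(\sigma,\varepsilon(\sigma)v/2))$. Apply Lemma \ref{lem:ext} to $f_{\sigma_0}$ and the stabilizer of $\sigma_0$ in $K$. Extend the result homogeneously to $\R^n$, and equivariantly to a family $R^\circ$ over $K\cdot\sigma_0$. Put
\[
R_\sigma=R^\circ_{r_1\sigma}\circ B_1(\sigma).
\]
Since $\det B_1=1$ and conjugation preserves degrees, all these maps have the same degree.

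c) Moving $v$ along a segment to $\varepsilon(\sigma)v^N/(2|v^N|)$ deforms $F\circ e$ to $f_\sigma(v^N/|v^N|)$. Follow this by the homotopy $f_{r_t\sigma}(B_t(\sigma)v^N/|v^N|)$, and then by a positive rescaling.
\end{proof}

\subsection{The stratum}

Consider the following subsets of $\Sigma$: the pieces $\Sigma_\alpha$ of dimension less than $\dim\Sigma^c$; the frontiers $\overline{\Sigma_\alpha}\setminus\Sigma_\alpha$; and the set of points at which $\Sigma^c$ is not a $C^2$ submanifold of dimension $\dim\Sigma^c$. They are invariant, semialgebraic, and of dimension less than $\dim\Sigma^c$. Let $\Sigma'$ be the union of their Zariski closures with $\Sigma\setminus\Sigma^c$.

Then $\Sigma'$ is a proper invariant algebraic subset of $\Sigma$, so it does not contain $\theta(\cP_Z)$. It therefore defines a natural set $Z'\subsetneq Z$. By Lemma \ref{lem:smooth}, $S=Z\setminus Z'$ is an analytic submanifold of codimension $c$.

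The sets $\Sigma_\alpha\setminus\Sigma'$ are closed, hence also open, in the $C^2$ manifold $\Sigma\setminus\Sigma'$. From now on we keep only the indices $\alpha$ for which $\Sigma_\alpha$ meets $\theta(\cP_Z)$, and we put
\[
\Sigma^\circ=\bigcup_\alpha(\Sigma_\alpha\setminus\Sigma'),\qquad
\cC=(\Sigma^\circ\times\R^n)\cap\bigcup_\alpha\cC_\alpha,\qquad
S_\alpha=\{x\in S:\theta(\cP_x)\subset\Sigma_\alpha\}.
\]
The $S_\alpha$ partition $S$ into open and closed subsets, invariant under symmetries by Lemma \ref{lem:frames}. The set $\cC$ is open in $\Sigma^\circ\times\R^n$, and $R$ and $\Phi$ are continuous over $\Sigma^\circ$.

To transplant the model to $M$, we need to read off from the jet at a point near $S$ both an approximate foot point on $S$ and the jet there. This is done in the next lemma, proved in Appendix \ref{app:tube}. Put $k''=k'+m$.

\begin{lemma}\label{lem:tube}
There are an open semialgebraic $K$-invariant set $\cT\subset J^{k''}$ and a continuous semialgebraic $K$-equivariant map $(\sigma,v)\colon\cT\to\Sigma^\circ\times\R^n$ with the following properties. For $p$ close to any $p_0\in\cP^{k''}_S$ we have $\theta(p)\in\cT$, and the values of $\sigma$ and $v$ at $\theta(p)$ satisfy:
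\begin{enumerate}
\item[a)] if $x(p)\in S$, then $\sigma=\theta^{k'}(p)$ and $v=0$;
\item[b)] if $x(p)\notin S$, then $(\sigma,v)\in\cC$, and the segment from $\theta^k(p)$ to $e(\sigma,v)$ lies in $\Omega$;
\item[c)] if $p=u\in O$ and $x(p)=\exp(\nu)$ with $\nu$ a small normal vector to $S$, then $u(v^N)=\nu+o(|\nu|)$ as $p\to p_0$, up to parallel transport.
\end{enumerate}
\end{lemma}

We also need a vector field on $S$ which points away from $Z'$. Let $h'$ be an equation of $\Sigma'$ and put $\varrho=|\hat h'|^2$. For $\beta\in\cT$, regard $D\varrho(\beta)$ as a vector, and let $y(\beta)$ be its orthogonal projection to $T_{\sigma(\beta)}$. Then $Y(x)=u\,y(\theta(u))$, $u\in O_x$, is a continuous vector field on $S$, tangent to $S$.

\begin{lemma}\label{lem:radial}
The zeros of $y\circ\theta$ on $\cP_S$ do not accumulate on $\cP_{Z'}$. The zero set of $Y$ in $S_\alpha$ is compact, and its index is $\chi_c(S_\alpha)$.
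\end{lemma}

\begin{proof}
Let $p(t)$ be an analytic arc of frames, with $x(t)=x(p(t))\in S$ for $t>0$ and $x(0)\in Z'$.

\emph{Claim: for small $t>0$, the vector $y(\theta(p(t)))$ has positive inner product with $\dot x(t)$, read in the frame $p(t)$.}

By Lemma \ref{lem:frames} a), for frames over $Z_0$ near $p(0)$ we have $\varrho(\theta(p))=|g(p)\,s(x(p))|^2$. Here $s$ is an analytic vector-valued function whose zero set in $Z_0$ is $Z'$. Differentiate this identity along the translates $p_v$ which lie over $S$. The inner product in the claim is found to be
\[
2\bigl\langle g(p(t))\,ds(\dot x(t)),\ g(p(t))\,s(x(t))\bigr\rangle+O\bigl(|s(x(t))|^2\bigr).
\]
Write $s(x(t))=t^is_0+O(t^{i+1})$ with $i\geq1$ and $s_0\neq0$. The expression equals $2i\,t^{2i-1}|g(p(0))s_0|^2+O(t^{2i})$, which proves the claim.

The first assertion follows by (T2). Now let $\rho(x)=\varrho(\theta(u))$, $u\in O_x$. This is a non-negative analytic function with zero set $Z'$, so $d\rho(\dot x(t))>0$ for small $t>0$ along every arc as above. By (T2) again, no convex combination of $Y$ and the gradient of $\rho|_S$ vanishes near $Z'$.

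Hence, for small $\delta>0$, the set $S^\delta_\alpha=S_\alpha\cap\{\rho\ge\delta\}$ is a compact manifold with boundary and a deformation retract of $S_\alpha$. Its interior contains all zeros of $Y|_{S_\alpha}$. On its boundary $Y$ is homotopic, without zeros, to the inward normal. By the Poincar\'e--Hopf theorem the index is $(-1)^{\dim S}\chi(S_\alpha)=\chi_c(S_\alpha)$.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Prop.~\ref{prop:step}]
Let $\cT^\times$ be the set of $\beta\in\cT$ such that $(\sigma,v)\in\cC$ and the segment from $j^k_0\beta$ to $e(\sigma,v)$ lies in $\Omega$. It is open, semialgebraic and $K$-invariant. Let $\cU$ be the interior of $\cP_S\cup\theta^{-1}(\cT^\times)$ in $\cP^{k''}$. By Lemma \ref{lem:tube}, it is a definable neighbourhood of $\cP_S$.

\medskip
\emph{The cut-off function.} On $J^{k'}$ put $a=\dist(\cdot,\Sigma)$ and $b=\dist(\cdot,\Sigma')$. On the closed set $\cP^{k''}\setminus\cU$, every zero of $a\circ\theta$ lies over $Z'$, so it is a zero of $b\circ\theta$. By (T1),
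\begin{equation}\label{eq:cut}
(b\circ\theta)^{m'}\le C\cdot(a\circ\theta)\qquad\text{on }\cP^{k''}\setminus\cU,
\end{equation}
for an integer $m'$ and a continuous function $C$. For a constant $\eta>0$, to be chosen below, put
\[
\tau=\frac{a}{\eta\,b^{m'+1}}\qquad\text{on }\{b>0\}.
\]

\emph{The new field.} Let $\widetilde\Omega\subset J^{k''}$ be the union of the following three open subsets of $\{b>0\}$:
\[
\{\tau>3,\ j^k_0\beta\in\Omega\},\qquad\cT^\times\cap\{b>0\},\qquad\cT\cap\{\tau<1\}.
\]
Writing $\sigma,v,y,\tau$ for the values at $\beta$, define $\widetilde F\colon\widetilde\Omega\to\R^n$ by
\[
\widetilde F(\beta)=
\begin{cases}
F(j^k_0\beta)&\text{if }\tau\ge3,\\
F\bigl((\tau-2)\,j^k_0\beta+(3-\tau)\,e(\sigma,v)\bigr)&\text{if }2\le\tau\le3,\\
\Phi_{2-\tau}(\sigma,v)&\text{if }1\le\tau\le2,\\
R_\sigma\bigl(v^N+(1-\tau)y\bigr)&\text{if }\tau\le1.
\end{cases}
\]
This map is well defined, continuous and $K$-equivariant. We have $v^N\perp y$, and $v^N\neq0$ on $\cT^\times$. So the zero set of $\widetilde F$ is the semialgebraic set $\{\tau<1,\ v^N=0,\ y=0\}$. Let $F'$ be the restriction of $\widetilde F$ to its complement $\Omega'$.

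Let $\cW\subset\cP^{k''}$ be the pull-back of the neighbourhood in Def.~\ref{def:field}, and put
\[
\cW'=\cW\setminus\{p\notin\cU:\ 3\eta\,C(p)\,b(\theta(p))\ge1\}.
\]
This is an open neighbourhood of $\cP_Z$, since $\cP_S\subset\cU$ and $b\circ\theta=0$ on $\cP_{Z'}$. For $p\in\cW'\setminus\cP_{Z'}$ there are three cases.
\begin{itemize}
\item If $p\notin\cU$, then $p\notin\cP_Z$, so $\theta^k(p)\in\Omega$. Also $\tau>3$ by \eqref{eq:cut}. Hence $\theta(p)\in\Omega'$.
\item If $p\in\cU\setminus\cP_S$, then $\theta(p)\in\cT^\times$. Hence $\theta(p)\in\Omega'$.
\item If $p\in\cP_S$, then $\theta(p)\in\cT$, $\tau=0$ and $v=0$. Hence $\theta(p)\in\widetilde\Omega$, and $\theta(p)\in\Omega'$ unless $y=0$.
\end{itemize}
By Lemma \ref{lem:radial}, $F'$ is therefore a natural field around $Z'$.

\medskip
\emph{The index.} Fix a compact neighbourhood $U$ of $Z$, in the interior of $M_0$, with $O|_U\subset\cW$. By compactness we can choose $\eta$ so small that $O|_U\subset\cW'$ and that $\tau\circ\theta>3$ on $O$ over the frontier of $U$. Then $\widetilde V(x)=u\,\widetilde F(\theta(u))$ is a continuous vector field on $U\setminus Z'$. It equals $V_F$ near the frontier of $U$ and $V_{F'}$ near $Z'$, and its zeros are those of $Y$. Let $\Delta_\alpha$ be a closed normal disc bundle of small radius over the manifold $S^\delta_\alpha$ from the proof of Lemma \ref{lem:radial}. By additivity of the index,
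\[
\Ind(F)=\Ind(F')+\sum_\alpha\Ind(\widetilde V,\Delta_\alpha).
\]

If the radius is small, then $\tau<1$ on $\Delta_\alpha$. There $\widetilde V$ is the composition of the vector field
\[
\zeta=u(v^N)+(1-\tau)\,u(y)
\]
with a fibrewise homogeneous map of $TM$, of mapping degree $\mu_\alpha$, which vanishes only on the zero section. Perturbing $\zeta$ to have isolated zeros, we see that $\Ind(\widetilde V,\Delta_\alpha)=\mu_\alpha\Ind(\zeta,\Delta_\alpha)$.

On $\Delta_\alpha$ the bundles $u(N_\sigma)$ and $u(T_\sigma)$ are close to the pull-backs of the normal and tangent bundles of $S$. We identify them by orthogonal projection. On the sphere bundle, the first component of $\zeta$ has positive inner product with the radial field $\nu$, by Lemma \ref{lem:tube} c). Over $\partial S^\delta_\alpha$, the second component has positive inner product with $Y$, by continuity. So the linear homotopy from $\zeta$ to $\nu+Y$ has no zeros on $\partial\Delta_\alpha$. Hence
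\[
\Ind(\zeta,\Delta_\alpha)=\Ind(Y,S^\delta_\alpha)=\chi_c(S_\alpha).\qedhere
\]
\end{proof}

\section{Finite orbits}

The localization formula produces an invariant stratum with non-zero Euler characteristic. In \S\ref{sub:closed} we replace this stratum by a closed manifold. In \S\ref{sub:nil} we conclude by induction on the dimension.

\subsection{From strata to closed manifolds}\label{sub:closed}

We use two constructions.

\medskip
\emph{Canonical principalization} (\cite[Thm.~1.10 and \S13]{BM97}, see also \cite{Wl}). Let $\cI$ be a coherent ideal on a closed analytic manifold $M$, with nowhere dense zero set $Z$. There is a finite sequence of blow-ups $M=M^0\leftarrow\dots\leftarrow M^r$, with closed smooth centres $C_j\subset M^j$ lying over $Z$, such that the preimage of $Z$ in $M^r$ is the union of the exceptional hypersurfaces. These are smooth and have normal crossings. Centres of codimension one are allowed. Every analytic diffeomorphism which preserves $\cI$ lifts to each $M^j$ and preserves $C_j$.

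For an analytic subset $Z$ we use the ideal generated by all global analytic functions vanishing on $Z$. It is coherent by (T4), and invariant whenever $Z$ is.

\medskip
\emph{Doubling.} Let $D$ be a closed smooth analytic hypersurface in a closed analytic manifold $C$. Cut $C$ along $D$ and take the double. For each chart $(s,z)$ of $C$ with $D=\{s=0\}$, and for each sign, give the double a chart $(t,z)$ in which the projection to $C$ is $(\pm t^2,z)$. The sign of $t$ distinguishes the two copies. A change of chart $s'=s\,\omega(s,z)$ becomes $t'=t\,|\omega(\pm t^2,z)|^{1/2}$, which is analytic. So the double is a closed analytic manifold, and analytic diffeomorphisms preserving $D$ lift to it. The same charts make the double of a compact manifold with boundary analytic.

\medskip
Analytic vector fields tangent to a centre, or to $D$, lift analytically as well. So both constructions preserve analytic actions of connected Lie groups.

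\begin{lemma}\label{lem:closed}
Let $\Gamma$ act analytically on a closed connected manifold $M$. Let $Z'\subset Z\subsetneq M$ be invariant analytic subsets, and let $S$ be an invariant union of components of $Z\setminus Z'$ with $\chi_c(S)\ne0$. Then a finite index subgroup $\Gamma'$ acts analytically on a closed connected manifold $M'$ with
\[
\dim M'<\dim M,\qquad\chi(M')\neq0,
\]
and there is a $\Gamma'$-equivariant map $M'\to M$. If $\Gamma$ is a connected Lie group, we can take $\Gamma'=\Gamma$.
\end{lemma}

\begin{proof}
Principalize $Z$, and let $E_j\subset M^j$ be the union of the preimages of the earlier centres. We regard $M^j\setminus E_j$ as an open subset of $M$. Then $Z$ is the disjoint union of the sets $C_j\setminus E_j$. By additivity, some component $C$ of some $C_j$ satisfies $\chi_c(S_1)\ne0$, where $S_1=S\cap(C\setminus E_j)$. We have $\dim C<\dim M$. Pass to the stabilizer of $C$.

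Let $Z''\subset C$ be the union of $C\cap E_j$ and the preimage of $Z'$. It is a proper invariant analytic subset, and $S_1$ is a union of components of $C\setminus Z''$. Principalizing $Z''$ does not change $S_1$. So we may assume that $Z''=D_1\cup\dots\cup D_r$, where the $D_i$ are smooth invariant hypersurfaces with normal crossings.

Double successively along $D_1$ and the preimages of $D_2,\dots,D_r$. We obtain an equivariant map $\widetilde C\to C$ which is locally of the form $(\pm t_1^2,\dots,\pm t_i^2,z)$. It is a covering of degree $2^r$ off $Z''$, and the preimages $\widetilde D_i$ are smooth with normal crossings. Each chart maps into a single closed orthant. Therefore the closure $C_S$ of the preimage of $S_1$ is open and closed in $\widetilde C$. By inclusion and exclusion,
\[
2^r\chi_c(S_1)=\sum_{A\subset\{1,\dots,r\}}(-1)^{|A|}\,\chi\Bigl(C_S\cap\bigcap_{i\in A}\widetilde D_i\Bigr).
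\]
So one of the closed manifolds on the right has a component $M'$ with $\chi(M')\neq0$. Pass to its stabilizer. A connected group preserves components, which gives the last assertion.
\end{proof}

\subsection{Nilpotent groups}\label{sub:nil}

\begin{lemma}\label{lem:central}
Let $\Gamma$ be an infinite nilpotent group of diffeomorphisms of a closed connected manifold $M$ with $\chi(M)\ne0$. Then the centre of $\Gamma$ contains an element $f\neq\mathrm{id}$ with $L(f)\neq0$.
\end{lemma}

\begin{proof}
We first show that the centre is infinite. Otherwise $\Gamma$ has finite exponent \cite[\S5.2]{Ro}. A maximal abelian normal subgroup of $\Gamma$ is its own centralizer \cite[\S5.2]{Ro}, so it is infinite. For some prime $p$ it then contains $(\Z/p)^r$ for every $r$. But the rank of an elementary abelian $p$-group acting effectively on $M$ is bounded \cite{MS}.

Suppose that a central element $g$ has infinite order. We use Fuller's argument. By the Cayley--Hamilton theorem, the identity of $H^*(M;\Q)$ is a linear combination of positive powers of $g^*$. So $\chi(M)$ is a linear combination of the numbers $L(g^i)$, $i\geq1$, and one of them is non-zero.

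Otherwise the centre is an infinite abelian torsion group. It has a finite subgroup $A$ with $|A|>|\chi(M)|$. The sum of a character over $A$ is a multiple of $|A|$, and hence so is $\sum_{f\in A}L(f)$. This sum therefore differs from $L(\mathrm{id})=\chi(M)$.
\end{proof}

\begin{thm}\label{thm:nil}
Let $M$ be a compact analytic manifold, possibly with boundary, with $\chi(M)\neq0$. Every action of a virtually nilpotent group on $M$ by analytic diffeomorphisms has a finite orbit. In particular, commuting analytic diffeomorphisms of $M$ have a common periodic point.
\end{thm}

\begin{proof}
The boundary $\partial M$ and the double $DM$ map equivariantly to $M$, and $2\chi(M)=\chi(DM)+\chi(\partial M)$. So we may assume that $M$ is closed. We argue by induction on $\dim M$, the case of dimension $0$ being clear.

It is enough to find a finite orbit for a subgroup of finite index. We may therefore assume that $M$ is connected and that the group $\Gamma$ is nilpotent. We may also assume that $\Gamma$ acts faithfully and is infinite.

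Take $f$ from Lemma \ref{lem:central}. Then $\Fix(f)\neq M$. Since $L(f)\ne0$, Cor.~\ref{cor:lef} provides sets $Z'\subset Z$ and $S$ as in Lemma \ref{lem:closed}. By induction, $\Gamma'$ has a finite orbit in $M'$. Its image is a finite $\Gamma'$-orbit in $M$.
\end{proof}

\begin{remark}
The antipodal map of $S^2$ shows that one cannot ask for a fixed point. Nor can ``nilpotent'' be replaced by ``metabelian'': the group generated by an irrational rotation and a non-zero translation of the plane acts on $\R P^2$ without finite orbits.
\end{remark}

\section{Further applications}\label{sec:appl}

We now use Theorem \ref{thm:loc} for vector fields, and then record two consequences of Theorem \ref{thm:nil}.

\subsection{Fixed points of Lie groups}

A connected Lie group is \emph{supersoluble} if its Lie algebra has a complete flag of ideals. For surfaces, the implication a)$\Rightarrow$b) below is the theorem of Hirsch and Weinstein \cite{HW}. Our converse for solvable groups extends an example from the same paper.

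\begin{thm}\label{thm:lie}
For a connected Lie group $G$ the following are equivalent:
\begin{enumerate}
\item[a)] $G$ is supersoluble;
\item[b)] every analytic action of $G$ on a compact manifold with non-zero Euler characteristic has a fixed point.
\end{enumerate}
\end{thm}

\begin{proof}
a)$\Rightarrow$b). As before, we may assume that $M$ is closed and connected, and we use induction on $\dim M$. Suppose that the action is not trivial. Its vector fields form a non-zero quotient of the Lie algebra $\mathfrak g$, so one of them, $X\neq0$, spans an ideal. Each element of $G$ multiplies $X$ by a positive constant, and so gives symmetries. The zero set of $X$ is a proper analytic subset of index $\chi(M)\ne0$. By Theorem \ref{thm:loc} and Lemma \ref{lem:closed} we get an equivariant map $M'\to M$ with $\dim M'<\dim M$ and $\chi(M')\ne0$. By induction $G$ fixes a point of $M'$, hence of $M$.

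b)$\Rightarrow$a). Suppose that $\mathfrak g$ is not solvable. Then it has a simple quotient $\mathfrak s$ of dimension $d\ge3$, on which $G$ acts irreducibly. So $G$ has no fixed point in the Grassmannian of $2$-planes in $\mathfrak s$, whose Euler characteristic is $\lfloor d/2\rfloor$.

Suppose that $\mathfrak g$ is solvable but not supersoluble. Take a non-supersoluble quotient $\mathfrak q$ of least dimension, and a minimal ideal $\mathfrak a\subset\mathfrak q$. Then $\mathfrak q/\mathfrak a$ is supersoluble, so $\dim\mathfrak a>1$. By Lie's theorem, $\mathfrak a$ is an abelian plane on which some $\operatorname{ad}\xi$ has non-real eigenvalues. The eigenvalues of $\operatorname{ad}\xi$ on $\mathfrak q/\mathfrak a$ are real. So the generalized eigenspaces for real eigenvalues add up to a subalgebra complementary to $\mathfrak a$.

Hence the universal cover of $G$ acts affinely on $\mathfrak a$, and its image contains all translations and the maps $e^{t\operatorname{ad}\xi}$. An affine map commuting with all of these is the identity, so the action descends to $G$. It extends to the projective closure $\R P^2$ of $\mathfrak a$. There is no fixed point: translations move the finite points, and $e^{t\operatorname{ad}\xi}$ rotates the line at infinity.
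\end{proof}

\begin{cor}
Every analytic action of a connected semisimple Lie group with finite centre on a compact manifold with non-zero Euler characteristic has a compact orbit.
\end{cor}

\begin{proof}
The subgroup $AN$ of an Iwasawa decomposition is supersoluble and cocompact.
\end{proof}

\subsection{Compact leaves and derived length}

\begin{cor}
Let $E\to B$ be a fibre bundle of closed connected manifolds whose fibre $M$ has $\chi(M)\neq0$, and suppose that $\pi_1(B)$ is virtually nilpotent. Then every transversely analytic foliation of $E$ which is complementary to the fibres has a compact leaf.
\end{cor}

\begin{proof}
The holonomy is an analytic action of $\pi_1(B)$ on $M$, and its finite orbits correspond to compact leaves.
\end{proof}

In particular, if $\chi(M)\neq0$, every analytic foliation of $T^k\times M$ close to the foliation by tori has a compact leaf. For surfaces $M$, this stability problem was treated in class $C^1$ in \cite{Bo90}.

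\begin{cor}
Let $M$ be a closed connected analytic $n$-manifold with $\chi(M)\ne0$. Every nilpotent group of analytic diffeomorphisms of $M$ has a finite index subgroup of derived length at most $n$.
\end{cor}

\begin{proof}
The stabilizer of a point in a finite orbit embeds in the group of germs of analytic diffeomorphisms of $(\mathbb C^n,0)$. Nilpotent subgroups of the latter have derived length at most $n$ \cite{MR}.
\end{proof}

For $S^2$ this goes back to Ghys \cite{Gh}.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:smooth}}\label{app:smooth}

We adapt the classical Jacobian argument for the regular points of a variety. Let $\cI$ be the set of polynomials, on jet spaces of any order, which vanish on $\theta(\cP_Z)$. Let $c$ be the maximal rank of $(DP_1,\dots,DP_i)$, over all finite families in $\cI$ and all points of $\theta(\cP_Z)$.

Take $l$ so large that $Z$ is defined by an algebraic subset of $J^l_0$ and that the rank $c$ is attained by polynomials on $J^l$. Let $h$ be an equation of the Zariski closure of $\theta^l(\cP_Z)$. The components of $\hat h$ generate the ideal $\cI\cap\R[J^l]$, and a) follows.

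For b), let $p=(\varphi,\lambda,Q)$, and put $f_P(v)=P(j_vX^p)$ for $P\in\cI$. Near $0$, the common zero set of these analytic functions is $\varphi^{-1}(Z)$, and the components of $\hat h$ suffice to define it. Choose components $P_1,\dots,P_c$ of $\hat h$ with independent total derivatives at $\theta(p)$. After renumbering the coordinates, $\partial(f_{P_1},\dots,f_{P_c})/\partial(v_1,\dots,v_c)$ is invertible at $0$. So $A=\{f_{P_1}=\dots=f_{P_c}=0\}$ is a germ of submanifold which contains $\varphi^{-1}(Z)$. The vector fields
\[
\xi_j(f)=\det\frac{\partial(f_{P_1},\dots,f_{P_c},f)}{\partial(v_1,\dots,v_c,v_j)},\qquad j>c,
\]
are tangent to $A$ and span its tangent spaces.

For $P\in\cI$ we have $\xi_j(f_P)=f_{P'}$, where $P'$ is a minor of size $c+1$ of the matrix $(DP_1,\dots,DP_c,DP)$. By maximality of $c$, $P'$ lies in $\cI$. So all derivatives of $f_P|_A$ vanish at $0$, and $f_P|_A=0$ by analyticity. Thus $A=\varphi^{-1}(Z)$ near $0$, which proves b).

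For c), let $\hat h(\beta)=0$ and $\beta'=(\varphi,a)\cdot\beta$. We show that $d\varphi(0)$ maps $\ker D\hat h(\beta')$ onto $\ker D\hat h(\beta)$. The first component of $D\hat h(\beta')w$ is $d\beta'(0)w$, which vanishes exactly when $d\beta(0)\,d\varphi(0)w$ does. Suppose that it vanishes, and put
\[
\beta_t=\beta-\beta(\varphi(tw)),\qquad\beta'_t=a(\cdot,\varphi^*\beta_t).
\]
These fields differ from $\beta$ and $\beta'$ by $O(t^2)$, and they vanish at $\varphi(tw)$ and at $tw$ respectively. Let $g_t\in G^l$ be the jet of $(\varphi,a)$ recentred at $tw$. Then
\[
h(j^l_{tw}\beta'_t)=g_t\cdot h(j^l_{\varphi(tw)}\beta_t).
\]
Differentiate at $t=0$, using $h(j^l_0\beta)=0$. The second components of $D\hat h(\beta')w$ and $D\hat h(\beta)\,d\varphi(0)w$ differ by the invertible map $g_0$. \qed

\subsection{Proof of Lemma \ref{lem:tube}}\label{app:tube}

We find the foot point by finitely many steps of Newton's method.

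For $\beta\in J^{k''}$ put $\Lambda=D\hat h(\beta)$. Restrict to the open set where the $c$ largest eigenvalues of $\Lambda^*\Lambda$ are positive and strictly larger than the others. Let $N_\beta$ be the sum of their eigenspaces and $\Pi$ the orthogonal projection to $N_\beta$. Put $\Lambda^+=(\Lambda^*\Lambda|_{N_\beta})^{-1}\Pi\Lambda^*$, so that $\Lambda^+\Lambda$ is the identity on $N_\beta$. Define vectors in $N_\beta$ by
\[
w_0=0,\qquad w_{i+1}=w_i-\Lambda^+\hat h(j^l_{w_i}\beta).
\]

Consider the points of $J^{k'}$ which have a unique nearest point in $\Sigma$, this point lying in $\Sigma^\circ$. Since $\Sigma^\circ$ is a $C^2$ submanifold and is open in $\Sigma$, the interior of this set is a neighbourhood of $\Sigma^\circ$. The nearest point map $\pi$ is continuous on it. Let $\cT$ be the set of $\beta$ for which $j^{k'}_{w_m}\beta$ lies in this interior, and put
\[
\sigma(\beta)=\pi(j^{k'}_{w_m}\beta),\qquad v(\beta)=-w_m .
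\]
All these constructions are continuous, semialgebraic and $K$-equivariant. If $p\in\cP_S$, then every $w_i$ vanishes. So $\theta(p)\in\cT$ and a) holds.

Now let $p=(\varphi,\lambda,Q)$ be close to $p_0\in\cP_S$, and put $\beta=\theta^{k''}(p)$. All estimates below are uniform in $p$. The subspace $N_\beta$ is close to the normal space of $S$ in the frame $p_0$. So it meets $\varphi^{-1}(S)$ transversally in a unique small point $w_*$, and $\delta=|w_*|$ is comparable to $d(p)$.

The map $w\mapsto\hat h(j^l_wX^p)$ vanishes at $w_*$ and has derivative $\Lambda$ at $0$. For $|w|=O(\delta)$, Taylor's formula gives $j^{k'}_w\beta=j^{k'}_wX^p+O(\delta^{m+1})$. Hence
\[
\hat h(j^l_w\beta)=\Lambda(w-w_*)+O(\delta\,|w-w_*|)+O(\delta^{m+1}).
\]
By induction, $w_i-w_*=O(\delta^{i+1})$ for $i\le m$.

Put $\sigma_*=j^{k'}_{w_*}X^p=\theta^{k'}(p_{w_*})$, which is a point of $\Sigma$. Then $j^{k'}_{w_m}\beta=\sigma_*+O(\delta^{m+1})$. As $\pi$ is the nearest point map, also $\sigma(\beta)=\sigma_*+O(\delta^{m+1})$. Since $k'\ge k+m$, Taylor's formula at $w_*$ gives
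\[
e(\sigma,v)=j^k_{-w_*}\sigma_*+O(\delta^{m+1})=\theta^k(p)+O(\delta^{m+1}).
\]

Suppose that $x(p)\notin S$, so that $\delta>0$. By \eqref{eq:loj}, the segment from $\theta^k(p)$ to $e(\sigma,v)$ lies in $\Omega$ once $p$ is close enough to $p_0$. The vector $v=-w_*+O(\delta^2)$ is small and non-zero. It lies in $N_\beta$, and $N_\beta$ and $N_\sigma$ have the same limit as $p\to p_0$. Hence $(\sigma,v)\in\cC$ and $v^N=-w_*+o(\delta)$. This proves b).

Finally let $p=u\in O$. In normal coordinates at $x(p)$, the nearest point of $S$ is $-u^{-1}\nu$. This vector and $w_*$ are both almost normal to $S$. Their difference is a chord of $S$, so it is almost tangent. The difference is therefore $o(\delta)$, which proves c). \qed

\begin{thebibliography}{BM97}

\bibitem[AZ]{AZ} {\sc I. Androulidakis and M. Zambon} Holonomy transformations for singular foliations. {\it Adv. Math.} {\bf 256} (2014), 348--397.

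\bibitem[Be]{Be} {\sc K. Behrend} Donaldson--Thomas type invariants via microlocal geometry. {\it Ann. of Math.} {\bf 170} (2009), 1307--1338.

\bibitem[BM88]{BM88} {\sc E. Bierstone and P. Milman} Semianalytic and subanalytic sets. {\it Publ. Math. IH\'ES} {\bf 67} (1988), 5--42.

\bibitem[BM97]{BM97} {\sc E. Bierstone and P. Milman} Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant. {\it Invent. Math.} {\bf 128} (1997), 207--302.

\bibitem[BCR]{BCR} {\sc J. Bochnak, M. Coste and M.-F. Roy} {\it Real algebraic geometry.} Springer, 1998.

\bibitem[Bo89]{Bo89} {\sc C. Bonatti} Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$. {\it Ann. of Math.} {\bf 129} (1989), 61--69.

\bibitem[Bo90]{Bo90} {\sc C. Bonatti} Diff\'eomorphismes commutants des surfaces et stabilit\'e des fibrations en tores. {\it Topology} {\bf 29} (1990), 101--126.

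\bibitem[Bo92]{Bo92} {\sc C. Bonatti} Champs de vecteurs analytiques commutants, en dimension 3 ou 4: existence de z\'eros communs. {\it Bol. Soc. Brasil. Mat.} {\bf 22} (1992), 215--247.

\bibitem[BS]{BS} {\sc C. Bonatti and B. Santiago} Existence of common zeros for commuting vector fields on three manifolds. {\it Ann. Inst. Fourier} {\bf 67} (2017), 1741--1781.

\bibitem[Br]{Br} {\sc G. Bredon} {\it Introduction to compact transformation groups.} Academic Press, 1972.

\bibitem[Ca]{Ca} {\sc H. Cartan} Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes. {\it Bull. Soc. Math. France} {\bf 85} (1957), 77--99.

\bibitem[DM]{DM} {\sc L. van den Dries and C. Miller} Geometric categories and o-minimal structures. {\it Duke Math. J.} {\bf 84} (1996), 497--540.

\bibitem[FS]{FS} {\sc B. Farb and P. Shalen} Real-analytic actions of lattices. {\it Invent. Math.} {\bf 135} (1999), 273--296.

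\bibitem[FHP]{FHP} {\sc J. Franks, M. Handel and K. Parwani} Fixed points of abelian actions. {\it J. Mod. Dyn.} {\bf 1} (2007), 443--464.

\bibitem[Fr]{Fr} {\sc J. Frisch} Points de platitude d'un morphisme d'espaces analytiques complexes. {\it Invent. Math.} {\bf 4} (1967), 118--138.

\bibitem[Fu]{Fu} {\sc F. B. Fuller} The existence of periodic points. {\it Ann. of Math.} {\bf 57} (1953), 229--230.

\bibitem[Gh]{Gh} {\sc \'E. Ghys} Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e. {\it Bol. Soc. Brasil. Mat.} {\bf 24} (1993), 137--178.

\bibitem[GM]{GM} {\sc M. Goresky and R. MacPherson} Local contribution to the Lefschetz fixed point formula. {\it Invent. Math.} {\bf 111} (1993), 1--33.

\bibitem[Gr]{Gr} {\sc M. Gromov} Rigid transformations groups. {\it G\'eom\'etrie diff\'erentielle (Paris, 1986)}, 65--139, Hermann, 1988.

\bibitem[Hi]{Hi} {\sc M. W. Hirsch} Zero sets of abelian Lie algebras of vector fields. {\it J. Lie Theory} {\bf 27} (2017), 907--914.

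\bibitem[HT]{HT} {\sc M. W. Hirsch and F.-J. Turiel} Zero sets of Lie algebras of analytic vector fields on real and complex 2-dimensional manifolds, II. arXiv:1606.08322.

\bibitem[HW]{HW} {\sc M. W. Hirsch and A. Weinstein} Fixed points of analytic actions of supersoluble Lie groups on compact surfaces. {\it Ergodic Theory Dynam. Systems} {\bf 21} (2001), 1783--1787.

\bibitem[Il]{Il} {\sc S. Illman} The equivariant triangulation theorem for actions of compact Lie groups. {\it Math. Ann.} {\bf 262} (1983), 487--501.

\bibitem[Li]{Li} {\sc E. Lima} Common singularities of commuting vector fields on 2-manifolds. {\it Comment. Math. Helv.} {\bf 39} (1964), 97--110.

\bibitem[MS]{MS} {\sc L. N. Mann and J. C. Su} Actions of elementary $p$-groups on manifolds. {\it Trans. Amer. Math. Soc.} {\bf 106} (1963), 115--126.

\bibitem[MR]{MR} {\sc M. Martelo and J. Rib\'on} Derived length of solvable groups of local diffeomorphisms. {\it Math. Ann.} {\bf 358} (2014), 701--728.

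\bibitem[Mo]{Mo} {\sc G. D. Mostow} Covariant fiberings of Klein spaces, II. {\it Amer. J. Math.} {\bf 84} (1962), 466--474.

\bibitem[Pl]{Pl} {\sc J. Plante} Fixed points of Lie group actions on surfaces. {\it Ergodic Theory Dynam. Systems} {\bf 6} (1986), 149--161.

\bibitem[Ri]{Ri} {\sc J. Rib\'on} Fixed points of nilpotent actions on surfaces of negative Euler characteristic. arXiv:2101.04871.

\bibitem[RS]{RS} {\sc R. Rim\'anyi and A. Sz\H ucs} Pontrjagin--Thom-type construction for maps with singularities. {\it Topology} {\bf 37} (1998), 1177--1191.

\bibitem[Ro]{Ro} {\sc D. J. S. Robinson} {\it A course in the theory of groups.} Second edition, Springer, 1996.

\bibitem[Sc]{Sc} {\sc M.-H. Schwartz} {\it Champs radiaux sur une stratification analytique.} Hermann, 1991.

\bibitem[W\l]{Wl} {\sc J. W\l odarczyk} Resolution of singularities of analytic spaces. {\it Proceedings of the G\"okova Geometry-Topology Conference 2008}, 31--63.

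\end{thebibliography}
\end{document}
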